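\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\title[The surface semi-geostrophic equation]{Finite-time blowup and lifespan for the surface semi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q86, 35B44, 35J96, 76U60}
\keywords{Surface semi-geostrophic equation, Monge-Amp\`ere equation, blowup, lifespan}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\pa{\partial}
\def\grad{\nabla}
\def\Id{\mathbb{I}}
\def\ep{\epsilon}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\sa{\mathsf{s}}
\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks

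\begin{abstract}
We prove that smooth periodic solutions of the surface semi-geostrophic (SSG) equation can blow up in finite time, from data that are arbitrarily small in $C^\infty$. We construct steady cellular flows and give an explicit supercritical condition on their perturbations, which involves only the temperature at two saddle points. As a consequence, the shortest lifespan for data of size $\ep$ is $\ep^{-1}$, up to a logarithm. The proof has a parallel in the geometric approach to critical thresholds of Tadmor \& Tan \cite{TT}, but treats flows with no continuous symmetry.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}
This paper deals with the breakdown of smooth solutions of the surface semi-geostrophic (SSG) equation
\begin{subequations}\label{eqs:SSG}
\begin{align}
 &\pa_t\theta+\grad^\perp\psi\cdot\grad\theta=0,\qquad \psi=\Phi|_{z=0},\label{eq:transport}\\
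 &\Delta\Phi=\det D_h^2\Phi\qquad\text{in }\Omega=\T^2\times(0,1),\label{eq:MA}\\
 &\pa_z\Phi|_{z=0}=\theta,\qquad \pa_z\Phi|_{z=1}=0.\label{eq:BC}
\end{align}
\end{subequations}
Here $\T=\R/2\pi\Z$, the surface temperature $\theta(\cdot,t):\T^2\to\R$ has mean zero, and $\Phi=\Phi(y_h,z,t)$. The subscript $h$ refers to the two horizontal variables, $\Delta$ is the three-dimensional Laplacian, and $\grad^\perp=(-\pa_2,\pa_1)$. We normalize $\psi$ to have mean zero. A \emph{classical solution} is a $C^\infty$ solution that lies on the elliptic branch of \eqref{eq:MA},
\begin{equation}\label{eq:elliptic}
 \Id-D_h^2\Phi>0\quad\text{on }\overline\Omega.
\end{equation}

The system goes back to Hoskins \cite{Hoskins}. It describes the three-dimensional semi-geostrophic flows of constant potential vorticity between two lids, one of which is isothermal. The physical position is $x=(y_h-\grad_h\Phi,z)$, and the generalized pressure is
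\begin{equation}\label{eq:P}
 P(x)=\max_{y_h\in\R^2}\Big\{x_h\cdot y_h-\tfrac12|y_h|^2+\Phi(y_h,x_3)\Big\}+\tfrac12x_3^2 .
\end{equation}
Condition \eqref{eq:elliptic} makes this change of variables invertible and $P$ convex. Up to signs and additive constants, the entries of $D^2P$ are the physical derivatives of the geostrophic wind and of the temperature. Dropping the right-hand side of \eqref{eq:MA} gives the surface quasi-geostrophic (SQG) equation of finite depth. Thus SSG is a fully nonlinear version of SQG.

The semi-geostrophic equations have global weak solutions \cite{BB,CF,ACDF}. Local smooth solutions were constructed on tori in \cite{Loeper} and in bounded domains in \cite{Wilkinson,Silini}, and a lower bound on the lifespan of small solutions on $\T^2$ was obtained in \cite{Armegioiu}. For \eqref{eqs:SSG}, with the two lids interchanged, Lisai \& Wilkinson \cite{LW} proved local existence for small data and stated the expectation that singularities form in finite time. This expectation rests on the work of Hoskins \& Bretherton \cite{HB}, whose fronts are plane solutions driven by an imposed strain or temperature gradient of infinite energy; see also \cite{CP}, and \cite{RB} for simulations. Plane solutions of \eqref{eqs:SSG} are steady, so a singularity of \eqref{eqs:SSG} must be three-dimensional and must generate its own strain. We know of no earlier proof that a classical solution of \eqref{eqs:SSG} breaks down, even for large data.

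Let $T_*$ denote the lifespan of the classical solution, which is unique and exists for all small smooth data by Theorem \ref{thm:local}. Our main result is the following.

\begin{theorem}\label{thm:main}
There are constants $\nu,\ep_0,C>0$ and smooth steady solutions $\bar\theta_\ep$ of \eqref{eqs:SSG}, $0<\ep\leq\ep_0$, with $\|\bar\theta_\ep\|_{C^k}\leq C_k\ep$ for every $k$, such that the following holds. Let $\theta_0\in C^\infty(\T^2)$ have mean zero, and put $\delta=\|\theta_0-\bar\theta_\ep\|_{C^2}$. If
\begin{equation}\label{eq:super}
 0<\delta\leq\ep^{1/\nu}\qquad\text{and}\qquad
 |\theta_0(0,0)-\theta_0(\pi,\pi)|\geq\delta^{1+\nu},
\end{equation}
then the classical solution with datum $\theta_0$ blows up in finite time:
\begin{equation}\label{eq:blowup}
 T_*\leq\frac C\ep\log\frac1\delta,\qquad
 \limsup_{t\to T_*-}\|D^2P(\cdot,t)\|_{L^\infty(\T^2\times\{0\})}=\infty.
\end{equation}
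\end{theorem}

\begin{remark}[{\bf Almost every direction is supercritical}]
Let $\chi$ be smooth with mean zero and $\chi(0,0)\neq\chi(\pi,\pi)$. Then $\bar\theta_\ep+s\chi$ satisfies \eqref{eq:super} for all small $s\neq0$. Only one hyperplane of directions is excluded. With strict inequalities, \eqref{eq:super} is open in $C^2$. So the blowup is stable, and it occurs for trigonometric polynomials.
\end{remark}

\begin{remark}[{\bf The role of the nonlinearity}]
Saddle points were proposed as a source of SQG singularities in \cite{CMT}, and the simple hyperbolic scenario was ruled out in \cite{Cordoba}. Our proof neither uses nor produces a singularity of SQG. It needs only stretching at a bounded exponential rate, as in the growth results \cite{Denisov,Zlatos,HK}. The Monge-Amp\`ere equation turns this stretching into blowup.
\end{remark}

The proof has a parallel in an idea of Tadmor \& Tan \cite[Section 5]{TT}, who built on Brenier \& Loeper \cite{BL}. For the Euler-Monge-Amp\`ere system they write both the Monge-Amp\`ere equation and the characteristic flow as pushforwards, and they locate the critical threshold where the flow ceases to be compatible with a smooth convex potential. Section \ref{sec:geometric} sets up a similar picture for SSG. In Section \ref{sec:threshold} we prove the threshold that convexity imposes here: a warm filament cannot be too thin. Section \ref{sec:LWP} contains the local theory, and Section \ref{sec:cell} the construction and stability of $\bar\theta_\ep$. In Section \ref{sec:blowup} we show that the flow drives a filament across the threshold. The argument also determines the shortest lifespan up to a logarithm.

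\begin{theorem}\label{thm:lifespan}
There are constants $c,C>0$ such that, for all small $\ep>0$:
\begin{itemize}
\item Lower bound: every smooth mean-zero datum with $\|\theta_0\|_{C^2}\leq\ep$ has $T_*\geq c\,\ep^{-1}$.
\item Upper bound: there is a smooth mean-zero datum with $\|\theta_0\|_{C^k}\leq C_k\ep$ for every $k$ and $T_*\leq C\ep^{-1}\log\ep^{-1}$.
\end{itemize}
\end{theorem}

\section{Preliminaries: a geometric approach}\label{sec:geometric}
Fix $\alpha=\frac14$ and write $\|\cdot\|_{k,\alpha}$ for the $C^{k,\alpha}$ norm. A mean-zero function $\theta$ is \emph{admissible} if \eqref{eq:MA}, \eqref{eq:BC} has a solution $\Phi\in C^{2,\alpha}(\overline\Omega)$ satisfying \eqref{eq:elliptic}. The linearization of \eqref{eq:MA} is the elliptic operator
\begin{equation}\label{eq:linearized}
 \pa_z^2+\operatorname{div}_h\big(\operatorname{cof}(\Id-D_h^2\Phi)\grad_h\big).
\end{equation}
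The difference of two solutions is annihilated by the operator attached to their average. Hence $\Phi$ is unique, and we write $\psi=\cT[\theta]$. Since $\det D_h^2\Phi$ has mean zero on horizontal planes, the implicit function theorem applies. It shows that admissibility is an open condition on mean-zero $\theta\in C^{k,\alpha}$, $k\geq1$, and that $\theta\mapsto\Phi\in C^{k+1,\alpha}$ is smooth. Schauder estimates for $\grad_h\Phi$, together with \eqref{eq:MA} for $\pa_z^2\Phi$, give
\begin{equation}\label{eq:schauder}
 \|\Phi\|_{k+1,\alpha}\leq C\|\theta\|_{k,\alpha},\qquad k\geq2,
\end{equation}
where $C$ depends on $k$, on $\|\Phi\|_{k,\alpha}$ and on the ellipticity constant. In particular $\Phi$ is smooth when $\theta$ is. In the lemmas below, admissible functions are assumed smooth.

The derivative of $\theta\mapsto\Phi$ at $0$ is the operator $\cN$ that solves $\Delta\Phi=0$ with \eqref{eq:BC}. It satisfies
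\begin{equation}\label{eq:N}
 \cN\theta|_{z=0}=-m(|D|)\theta,\qquad \|\grad\cN\theta\|_{L^2}^2=\langle m(|D|)\theta,\theta\rangle,\qquad m(r)=\frac{\coth r}{r},
\end{equation}
where $m(|D|)$ is set to zero on constants. The function $p=P-\frac12|x|^2$ is periodic, and $\grad p(x)=\grad\Phi(x_h+\grad_hp(x),x_3)$. Hence, for $\theta_1,\theta_2$ small in $C^{1,\alpha}$,
\begin{equation}\label{eq:smalllin}
 \|\grad P_1-\grad P_2-\grad\cN(\theta_1-\theta_2)\|_{L^\infty}\leq C\big(\|\theta_1\|_{1,\alpha}+\|\theta_2\|_{1,\alpha}\big)\|\theta_1-\theta_2\|_{1,\alpha}.
\end{equation}

\subsection{Pushforwards}
We lift periodic objects to the covering space when needed. Integrals are taken over one period. Let
\[
 P^*(y)=\max_{x\in\R^2\times[0,1]}\{x\cdot y-P(x)\},\qquad K=\{y\in\R^3:\ \theta(y_h)\leq y_3\leq1\}.
\]

\begin{lemma}[The elliptic problem as a pushforward]\label{lem:PF}
Let $\theta$ be admissible. Then $D^2P>0$, $\det D^2P=1$, and $\grad P$ is a diffeomorphism of $\R^2\times[0,1]$ onto $K$. The function $P^*$ is convex, $C^{1,1}$ and nondecreasing in $y_3$. Moreover,
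\begin{equation}\label{eq:dual}
 \det D^2P^*=\mathbf 1_K\ \text{ a.e.},\qquad P^*(y)=\tfrac12|y_h|^2-\psi(y_h)\quad\text{for }y_3\leq\theta(y_h).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:P}, $\grad P(x)=(y_h,z+\pa_z\Phi)$ and $D_h^2P=(\Id-D_h^2\Phi)^{-1}$. The Schur complement of this block in $D^2P$ is $1+\pa_z^2\Phi$, which equals $\det(\Id-D_h^2\Phi)>0$ by \eqref{eq:MA}. This gives the claims on $P$, since $z+\pa_z\Phi$ increases from $\theta$ to $1$. The maximizer in the definition of $P^*$ is $\grad P^*(y)$, and it is Lipschitz in $y$ because $P$ is uniformly convex. It equals $(\grad P)^{-1}(y)$ on $K$. Below $K$ it equals $(y_h-\grad\psi(y_h),0)$, and above $K$ it lies on the upper lid. This gives \eqref{eq:dual}.
\end{proof}

Let $J(a_1,a_2,a_3)=(-a_2,a_1,0)$.

\begin{lemma}[The characteristic flow as a pushforward]\label{lem:flow}
For each classical solution there is a smooth divergence-free field $u$ on $\overline\Omega$, tangent to the lids, such that
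\begin{equation}\label{eq:SG}
 (\pa_t+u\cdot\grad)\grad P=J(\grad P-x).
\end{equation}
The energy $\int_\Omega\big(\frac12|\grad_hp|^2-x_3\pa_3P\big)dx$ is conserved.
\end{lemma}
\begin{proof}
The field $J(y-\grad P^*(y))$ is horizontal, divergence-free, and smooth on $K=K_t$. On the graph of $\theta$ it equals $(\grad^\perp\psi,0)$. By \eqref{eq:transport}, its flow $Y_t$ maps $K_0$ onto $K_t$. So $X_t=\grad P_t^*\circ Y_t\circ\grad P_0$ is a family of volume-preserving diffeomorphisms of $\overline\Omega$, and its velocity $u$ satisfies \eqref{eq:SG}. The material derivative of the energy density is $-u\cdot\grad(P-\frac12|x_h|^2)$, whose integral is zero.
\end{proof}

The next lemma needs no bound on the Hessian of $P$. The $L^2$ estimate is a periodic version of a known stability bound for optimal maps, see \cite{MBNW}.

\begin{lemma}\label{lem:stab}
Let $\theta,\tilde\theta$ be admissible, with $|\theta|,|\tilde\theta|\leq h/2$ for some $h\leq1$. Suppose that $|\grad\tilde\theta|\leq1$ and $\frac12\Id\leq D^2\tilde P\leq2\Id$. Then $E=\|\grad P-\grad\tilde P\|_{L^2(\Omega)}$ satisfies, with an absolute constant $C$,
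\begin{gather}
 \|\grad P^*-\grad\tilde P^*\|_{L^\infty(\R^3)}\leq CE^{1/4},\label{eq:Linf}\\
 E^2\leq C\big(h\|\theta-\tilde\theta\|_{L^2}^2+h^{-1}\|\theta-\tilde\theta\|_{\dot H^{-1}}^2\big).\label{eq:L2}
\end{gather}
\end{lemma}
\begin{proof}
Put $w=P-\tilde P$. Convexity and periodicity bound $\grad_hw$, and Lemma \ref{lem:PF} bounds $\pa_3w$. Thus $\operatorname{osc}w\leq C\|\grad w\|_{L^4}\leq CE^{1/2}$. By the uniform convexity of $\tilde P$, the maximizers of $x\cdot y-P(x)$ and $x\cdot y-\tilde P(x)$ are at most $2(\operatorname{osc}w)^{1/2}$ apart. This is \eqref{eq:Linf}.

Let $Y,\tilde Y$ be random points whose laws, modulo periods, are uniform on $K,\tilde K$. Then $X=\grad P^*(Y)$ and $\tilde X=\grad\tilde P^*(\tilde Y)$ are both uniform on $\Omega$. By convexity,
\[
 (X-\tilde X)\cdot(Y-\tilde Y)\geq w(X)-w(\tilde X)+\tfrac14|X-\tilde X|^2.
\]
Taking expectations gives $\|X-\tilde X\|_{L^2}\leq4\|Y-\tilde Y\|_{L^2}$. Since $|\grad w(X)|\leq|Y-\tilde Y|+2|X-\tilde X|$, we get $E\leq C\|Y-\tilde Y\|_{L^2}$.

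It remains to choose the coupling. Above the level $y_3=h$ take $Y=\tilde Y$. Below it, the horizontal marginals are $h-\theta$ and $h-\tilde\theta$. They have equal mass and lie in $[h/2,2h]$. The Benamou-Brenier formula \cite{BB2}, applied to their linear interpolation, gives a coupling of quadratic cost at most $2h^{-1}\|\theta-\tilde\theta\|_{\dot H^{-1}}^2$. Match the columns $[\theta(Y_h),h]$ and $[\tilde\theta(\tilde Y_h),h]$ affinely. Then
$|Y_3-\tilde Y_3|\leq|\theta-\tilde\theta|(Y_h)+|Y_h-\tilde Y_h|$, and \eqref{eq:L2} follows.
\end{proof}

\subsection{A comparison with the Euler-Monge-Amp\`ere system}
In \cite{TT}, with unit force constant, particles obey $\ddot X=-(X-\grad v(X))$, where $v$ is convex and $\det D^2v$ is the transported density. Here they obey $\dot Y=J(Y-\grad P^*(Y))$, and the transported density is $\mathbf 1_K$. Radial symmetry makes the flow of \cite{TT} explicit, and the resulting threshold is violated whenever there is vacuum. In our setting the vacuum below $K$ is the subgraph of $\theta$, so a warm filament is a narrow crevice of vacuum inside $K$. We have no formula for the flow. The two lemmas of the next section take its place.

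\section{A threshold for thin vacuum regions}\label{sec:threshold}
In this section $B_r\subset\R^3$ and all constants are absolute. We use the following classical facts, see \cite{Figalli}.

First, let $S\subset\R^3$ be bounded, open and convex, and let $\phi\in C^{1,1}(\overline S)$ be convex with $\phi=0$ on $\pa S$. Let $S'$ be the dilate of $S$ by $\frac12$ about the center of its John ellipsoid. The affine invariant forms of Alexandrov's maximum principle and of the interior gradient bound are
\begin{gather}
 |\phi(y)|^3\leq C\,\frac{\sup_Sy_3-y_3}{\sup_Sy_3-\inf_Sy_3}\,|S|\int_S\det D^2\phi\qquad(y\in S),\label{eq:A1}\\
 |S|\int_{S'}\det D^2\phi\leq C\sup_S|\phi|^3.\label{eq:A2}
\end{gather}
Second, the Dirichlet problem for the Monge-Amp\`ere equation in a ball, with bounded nonnegative right-hand side and continuous boundary data, has a convex Alexandrov solution, and the comparison principle holds. Third, a solution of $\det D^2f=1$ that is affine on the boundary of a convex set comparable to $B_1$ is smooth inside, with universal interior bounds on all derivatives.

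\subsection{The threshold}
The following lemma is a quantitative form of Caffarelli's localization argument \cite{Caf1} that allows vacuum.

\begin{lemma}\label{lem:thick}
There are $c>0$ and $\kappa\geq3$ with the following property. Let $0<\sigma\leq\frac12$, and let $v\in C^{1,1}(\overline B_1)$ be convex and nonnegative, with
\[
 |\grad v(y)-y|\leq\tfrac1{10},\qquad \det D^2v\leq1,\qquad v(0,0,s)=0\quad\text{for }0\leq s\leq\sigma.
\]
Then $Z=\{y\in B_1:\ y_3>0,\ \det D^2v<1\}$ has measure $|Z|\geq c\,\sigma^\kappa$.
\end{lemma}
\begin{proof}
For $0<e\leq\frac14$ let $S_e=\{y\in B_1:v(y)<ey_3\}$ and $H(e)=\sup_{S_e}y_3$. Since $v\geq\frac25$ on $\pa B_1$, the convex set $S_e$ is compactly contained in $B_1$. We have $\inf_{S_e}y_3=0$ and $\sigma\leq H(e)\leq1$. Since $|\grad v|\leq2$, the set $S_e$ contains the ball of radius $e\sigma/3$ about $(0,0,\sigma)$.

Suppose that $e\leq\frac18$ and $|Z|\leq|S_e|/16$. Take $S=S_{2e}$ and $\phi=v-2ey_3$. Then
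\[
 \int_{S'}\det D^2\phi\geq\frac{|S|}8-|Z|\geq\frac{|S|}{16},\qquad \sup_S|\phi|\leq2eH(2e).
\]
So \eqref{eq:A2} gives $|S|^2\leq C(eH(2e))^3$. At a highest point of $\overline{S_e}$ we have $\phi=-eH(e)$. With $q=H(e)/H(2e)$, \eqref{eq:A1} gives $(eH(e))^3\leq C(1-q)|S|^2$. Hence $q^3\leq C(1-q)$, and $q\leq q_0$ for an absolute $q_0<1$.

Let $j$ be the least integer with $q_0^j<\sigma$, and let $e_j=2^{-j-2}$. If $|Z|\leq|S_{e_j}|/16$, then the previous step applies $j$ times and gives $H(e_j)\leq q_0^j<\sigma$, which is false. Therefore $|Z|\geq c(2^{-j}\sigma)^3\geq c\,\sigma^\kappa$.
\end{proof}

\subsection{Regularity above the scale of the vacuum}
The second lemma is one step of Caffarelli's perturbation scheme \cite{Caf2}, with the error measured in $L^1$.

\begin{lemma}\label{lem:improve}
There are $\vartheta\in(0,\frac18)$ and $\omega_0,C>0$ with the following property. Let $0<\omega\leq\omega_0$. Let $Q$ be a quadratic polynomial with $\det D^2Q=1$ and $\frac12\Id\leq D^2Q\leq2\Id$, and let $v\in C^{1,1}(\overline B_1)$ be convex, with
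\[
 |v-Q|\leq\omega,\qquad\det D^2v\leq1,\qquad\int_{B_1}(1-\det D^2v)\leq\omega^4.
\]
Then there is a quadratic polynomial $Q'$ with $\det D^2Q'=1$, $|D^2Q'-D^2Q|\leq C\omega$, and $|v-Q'|\leq\omega\vartheta^2$ on $B_\vartheta$.
\end{lemma}
\begin{proof}
Solve $\det D^2f=1$ and $\det D^2\phi=1-\det D^2v$ in $B_1$, with $f=v$ and $\phi=0$ on $\pa B_1$. By comparison, $|f-Q|\leq\omega$ and $v+\phi\leq f\leq v$. By Alexandrov's maximum principle, $|\phi|\leq C\omega^{4/3}$.

Let $l$ be the affine part of $Q$. The set $\{f<l+\frac18\}$ lies between $B_{1/3}$ and $B_{3/4}$, so $f$ has universal bounds on its derivatives of order at least two in $B_{1/4}$. There $f-Q$ solves a linear, uniformly elliptic equation with smooth coefficients. Hence $\|f-Q\|_{C^3(B_{1/8})}\leq C\omega$. Let $Q'$ be the second-order Taylor polynomial of $f$ at $0$. Then $|v-Q'|\leq C\omega\vartheta^3+C\omega^{4/3}$ on $B_\vartheta$. Choose $\vartheta$ and then $\omega_0$ small.
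\end{proof}

\section{Local wellposedness}\label{sec:LWP}
The local theory of \cite{LW} covers small data. We need it for all admissible data, together with a continuation criterion.

\begin{theorem}\label{thm:local}
Every smooth admissible $\theta_0$ generates a unique classical solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\limsup_{t\to T_*-}\|D^2P\|_{L^\infty(\T^2\times\{0\})}=\infty$.
\end{theorem}

The criterion depends on a Schauder estimate that is linear in the top norm.

\begin{lemma}\label{lem:linearS}
If $\theta$ is admissible and $|D^2P|\leq\Lambda$, then $[D^2P]_\alpha\leq C(\Lambda)\big(1+[\grad\theta]_\alpha\big)$.
\end{lemma}
\begin{proof}
Since $\det D^2P=1$, the function $P$ is uniformly convex and $\grad\theta$ is bounded in terms of $\Lambda$. Put $\mathbf e=(-\grad\theta(\grad_hP),1)$ on the lower lid and $\mathbf e=(0,0,1)$ on the upper lid. Differentiating the boundary conditions $\pa_3P=\theta(\grad_hP)$ and $\pa_3P=1$ gives
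\begin{equation}\label{eq:oblique}
 (D^2P\,\mathbf e)_h=0\quad\text{on }\pa\Omega,\qquad [\mathbf e]_\alpha\leq C[\grad\theta]_\alpha\quad\text{on each lid}.
\end{equation}

Suppose the lemma fails along a sequence $P_j$, with $M_j=[D^2P_j]_\alpha\geq j(1+[\grad\theta_j]_\alpha)$. Choose points $x_j,x_j'$ at distance $d_j$ whose Hessians differ by at least $\frac12\mu_j$, where $\mu_j=M_jd_j^\alpha$. Then $\mu_j\leq4\Lambda$ and $d_j\to0$. Let $Q_j$ be the second-order Taylor polynomial of $P_j$ at $x_j$, and set
\[
 w_j(x)=\mu_j^{-1}d_j^{-2}(P_j-Q_j)(x_j+d_jx),\qquad\text{so that }[D^2w_j]_\alpha\leq1.
\]
Along a subsequence, $\mu_j\to\mu$, $D^2Q_j\to A>0$, and $w_j\to w$ locally in $C^2$, on $\R^3$ or on a closed half-space. The limit $w$ is not quadratic, and $|w|\leq C|x|^{2+\alpha}$. In the half-space case the rescaled vectors $\mathbf e$ tend to a constant vector with third component $1$, and their local oscillation is $o(\mu_j)$. So \eqref{eq:oblique} shows that, on the boundary plane, $((A+\mu D^2w)\mathbf e)_h=0$ and $(D^2w\,\mathbf e)_h$ is constant.

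Suppose $\mu>0$. Then $W=\frac12Ax\cdot x+\mu w$ is convex, $\det D^2W=1$, and $\pa_{\mathbf e}W$ is constant on the boundary plane, if there is one. Make $\mathbf e$ vertical by a shear, subtract a linear function, and reflect evenly. This gives an entire convex $C^2$ solution, which is quadratic by the J\"orgens-Calabi-Pogorelov theorem. This is a contradiction.

Suppose $\mu=0$. Then $\operatorname{tr}(A^{-1}D^2w)=0$. On the boundary plane, $\mathbf e$ is conormal and $\pa_{\mathbf e}w$ is affine. After a linear change of variables, $w$ is harmonic with affine Neumann data. Subtract a harmonic quadratic polynomial and reflect. Liouville's theorem shows that $w$ is quadratic, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
For $\pa_t\theta+U\cdot\grad\theta=0$ and $k\geq1$ we have the standard estimate
\begin{equation}\label{eq:transportest}
 \|\theta(t)\|_{k,\alpha}\leq\|\theta_0\|_{k,\alpha}+C\int_0^t\big(\|\grad U\|_{L^\infty}\|\theta\|_{k,\alpha}+\|\grad\theta\|_{L^\infty}\|U\|_{k,\alpha}\big)ds.
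\end{equation}
Starting from $\theta^0=\theta_0$, let $\theta^{j+1}$ be the transport of $\theta_0$ by $\grad^\perp\cT[\theta^j]$. By \eqref{eq:schauder} and \eqref{eq:transportest} with $k=2$, on a short time interval the iterates stay bounded in $C^{2,\alpha}$. By interpolation they stay in a small $C^{1,\alpha}$ neighborhood of $\theta_0$, so they remain admissible. By induction on $k$, the same two estimates bound them in every $C^{k,\alpha}$ on that interval.

The difference of two potentials solves a linear Neumann problem for an operator of the form \eqref{eq:linearized} with smooth coefficients. Therefore
$\|\cT[\theta]-\cT[\tilde\theta]\|_{H^1}\leq C\|\theta-\tilde\theta\|_{L^2}$.
The $L^2$ energy estimate now gives convergence of the iterates, and also uniqueness.

Suppose that $T_*<\infty$ and that $D^2P$ stays bounded on the lower lid. Write $(P^{ij})=(D^2P)^{-1}$. Differentiating $\det D^2P=1$ gives $P^{ij}\pa_{ij}\pa_3P=0$ and $P^{ij}\pa_{ij}\Delta P\geq0$. On the upper lid $\pa_3P$ is constant, so the first identity yields $\pa_3\Delta P=0$ there. By the maximum principle and Hopf's lemma, $D^2P$ is bounded in $\Omega\times[0,T_*)$. Then $D^2\Phi$ is bounded, \eqref{eq:elliptic} holds uniformly, and Lemma \ref{lem:linearS} gives $\|\Phi\|_{2,\alpha}\leq C(1+\|\theta\|_{1,\alpha})$. By \eqref{eq:transportest} and Gr\"onwall's inequality, $\|\theta\|_{1,\alpha}$ is bounded. Induction with \eqref{eq:schauder} bounds all higher norms. So $\theta(t)$ has a smooth admissible limit at $T_*$ and the solution continues, contrary to maximality.
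\end{proof}

\section{Cellular flows and their stability}\label{sec:cell}
We want a steady flow with saddle points, whose temperature is constant near the separatrices, and whose perturbations grow much more slowly than the saddles stretch. We obtain it by flattening
\[
 g_0(y_h)=\cos y_1-\cos y_2=2\sin\frac{y_2+y_1}2\,\sin\frac{y_2-y_1}2 .
\]
Denisov \cite{Denisov} and Zlato\v{s} \cite{Zlatos} combined the stability of a cellular flow with its saddles to obtain gradient growth for the Euler equations.

The saddles of $g_0$ are $\sa_1=(0,0)$ and $\sa_2=(\pi,\pi)$, and $D=\{0<y_2\pm y_1<2\pi\}$ is one of its square cells. For small $\eta>0$ let $F$ be smooth and odd, with
\[
 F=0\text{ on }[-\eta,\eta],\quad F'=1\text{ off }[-2\eta,2\eta],\quad 0\leq F'\leq1,\quad|F''|\leq C/\eta.
\]
Then $|F(s)-s|\leq2\eta$. In this section $c$ and $C$ are absolute constants, dependence on $\eta$ is shown by a subscript, and $\ep$ is small depending on $\eta$.

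Put $m_1=m(1)$ and $\cL=m(|D|)/m_1$. Let $\Pi$ be the projection on the Fourier modes with $|n|=1$. Then $\cL\Pi=\Pi$ and $\|(1-\Pi)\cL\|_{L^2\to L^2}<2^{-1/2}$.

\subsection{Construction}
Let $\mathcal S$ be the class of mean-zero functions that are even in $y_1$ and in $y_2$ and invariant under $(y_1,y_2)\mapsto(y_2+\pi,y_1+\pi)$. Note that $\Pi\mathcal S=\R g_0$.

\begin{proposition}\label{prop:steady}
For small $\eta$ there are a smooth $g\in\mathcal S$ and $\lambda=1+O(\eta)$ such that
\[
 g=\lambda\cL F(g),\qquad g(y_2,y_1)=-g(y_1,y_2),\qquad g\geq c\,g_0\ \text{ in }D.
\]
The function $\Theta=\lambda F(g)/m_1$ satisfies $\|\Theta\|_{1,\alpha}\leq C\eta^{-1/4}$. For small $\ep$ there is a steady classical solution of \eqref{eqs:SSG} of the form
\begin{equation}\label{eq:steady}
 \bar\psi=-\ep g_\ep,\qquad\bar\theta=\theta_c+\frac{\ep\lambda_\ep}{m_1}F(g_\ep).
\end{equation}
Here $\theta_c$ is a constant, $g_\ep\in\mathcal S$, and $\|g_\ep-g\|_{3,\alpha}+|\lambda_\ep-\lambda|\leq C_\eta\ep$. Moreover $\|\bar\theta\|_{C^k}\leq C_{k,\eta}\ep$ for every $k$.
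\end{proposition}
\begin{proof}
A function in $\mathcal S$ that is antisymmetric in $(y_1,y_2)$ is odd across the sides of $D$. Since $m(r)=\sum_{j\in\Z}(r^2+\pi^2j^2)^{-1}$, the operator $m(|D|)$ acts on such functions as a sum of Dirichlet resolvents of $D$. It therefore preserves nonnegativity in $D$ and dominates $(-\Delta_D)^{-1}$. The inequality $|\sin js|\leq j\sin s$ on $(0,\pi)$ shows that, at large times, the Dirichlet heat kernel of $D$ is at least half of its first term. Consequently
\begin{equation}\label{eq:positive}
 f\geq0\text{ in }D\quad\Longrightarrow\quad\cL f\geq c\,\langle f,g_0\rangle\,g_0\text{ in }D.
\end{equation}

Consider the closed convex set of antisymmetric $g\in\mathcal S\cap L^2$ with $g\geq0$ in $D$, $\Pi g=g_0$ and $\|g-g_0\|_{L^2}\leq C_1\eta$. On this set define
\[
 g\mapsto\lambda(g)\cL F(g),\qquad\lambda(g)=\frac{\|g_0\|_{L^2}^2}{\langle F(g),g_0\rangle}=1+O(\eta).
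\]
The image is within $2^{-1/2}\lambda(g)(C_1+C)\eta$ of $g_0$. So the set is mapped into itself if $C_1$ is large and $\eta$ is small. The map is continuous and compact, and Schauder's theorem gives a fixed point. The bound $g\geq cg_0$ follows from \eqref{eq:positive}.

The operator $\cL$ gains one derivative and $F$ is $1$-Lipschitz. Hence $g$ is bounded successively in $H^1$, $H^2$ and $C^{1,\alpha}$, uniformly in $\eta$, and $g$ is smooth. Since $[F']_\alpha\leq C\eta^{-\alpha}$, the bound on $\Theta$ follows.

Any pair \eqref{eq:steady} with $\bar\psi=\cT[\bar\theta]$ is steady. So we solve
\[
 g_\ep+\ep^{-1}\cT\Big[\frac{\ep\lambda_\ep}{m_1}\big(F(g_\ep)-\operatorname{mean}F(g_\ep)\big)\Big]=0,\qquad\Pi g_\ep=g_0,
\]
in $\mathcal S\cap C^{3,\alpha}$. The equation extends smoothly to $\ep=0$, where $(g,\lambda)$ solves it. Its linearization there is
\[
 (f,s)\mapsto f-\lambda\cL(F'(g)f)-s\,g/\lambda,\qquad\Pi f=0,\quad s\in\R,
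\]
which is Fredholm of index zero. For an element of the kernel, applying $1-\Pi$ gives $\|f\|_{L^2}\leq C\eta|s|$, and applying $\Pi$ gives $|s|\leq C\|f\|_{L^2}$. So the kernel is trivial and the implicit function theorem applies. The higher bounds follow by induction from \eqref{eq:schauder}.
\end{proof}

We record the phase portrait of $\bar U=\grad^\perp\bar\psi$. Since $g\geq cg_0$ in $D$, the zero set of $g$ is that of $g_0$, and $\grad g\neq0$ on the open sides of the cells. At the corners, $D^2g=\pm\operatorname{diag}(-\gamma_0,\gamma_0)$ with $\gamma_0\geq c$. By symmetry, $\sa_1$ and $\sa_2$ remain critical points of $g_\ep$ and lie on the same level. By the Morse lemma and the implicit function theorem, this level set is a small deformation of the zero set of $g$. It consists of the saddles and of heteroclinic orbits, each of which joins a translate of $\sa_1$ to a translate of $\sa_2$, in one direction or the other. At both saddles, $D\bar U$ has eigenvalues $\pm\gamma$, where
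\begin{equation}\label{eq:gamma}
 \gamma=\ep\gamma_0+O_\eta(\ep^2)\geq c\,\ep.
\end{equation}

\subsection{Stability}
We combine the energy-Casimir method of Arnold \cite{Arnold} with a relative energy of the type used in \cite{BC,FT}. The estimate uses no bound on the derivatives of the solution, so it holds up to the blowup time.

\begin{proposition}\label{prop:stable}
If $\eta$ is small enough, then for all small $\ep$ the following holds. Let $\theta$ be a classical solution with $\|\theta_0-\bar\theta\|_{L^\infty}\leq\delta\leq\ep$. Then
\[
 \|\grad P(\cdot,t)-\grad\bar P\|_{L^2}^2\leq C_\eta\,\delta\,e^{\gamma t/4},\qquad0\leq t<T_*.
\]
\end{proposition}
\begin{proof}
Put $b=\theta-\bar\theta$ and $w=P-\bar P$, and write $\|\cdot\|$ for $L^2$ norms. Since $\theta$ is transported, $|\theta|+|b|\leq C_\eta\ep$ at all times.

\emph{Step 1: linearization.} We claim that
\begin{equation}\label{eq:lin}
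 \|\grad w-\grad\cN b\|\leq\eta\|b\|,\qquad\|\grad w\|_{L^\infty}\leq C_\eta\ep^{1/4}.
\end{equation}
Let $b'$ be the part of $b$ with frequencies $|n|\leq n_0$, where $n_0$ depends only on $\eta$. Then $\tilde\theta=\bar\theta+b'$ is $O_\eta(\ep)$ in $C^{1,\alpha}$, so it is admissible. By \eqref{eq:smalllin},
\[
 \|\grad\tilde P-\grad\bar P-\grad\cN b'\|\leq C_\eta\ep\|b\|.
\]
By \eqref{eq:L2} with $h=1/n_0$, and by \eqref{eq:N},
\[
 \|\grad P-\grad\tilde P\|+\|\grad\cN(b-b')\|\leq Cn_0^{-1/2}\|b\|.
\]
Choosing $n_0$ large and then $\ep$ small gives the first claim. In particular $\|\grad w\|\leq C_\eta\ep$. Every point $y=\grad P(x)$ is within $C_\eta\ep$ of $\bar K$, so $|y-\grad\bar P(\grad\bar P^*(y))|\leq C_\eta\ep$. Since $x=\grad P^*(y)$, the second claim follows from \eqref{eq:Linf}.

\emph{Step 2: relative energy.} Extend $\bar p$ to $\T^2\times\R$ with $C^3$ norm $O_\eta(\ep)$. Let $\bar P^\circ$ be the Legendre transform on $\R^3$ of the extended $\bar P$, and put $\bar x=\grad\bar P^\circ(\grad P(x))$. Then $\grad\bar P(\bar x)=\grad P(x)$, so
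\begin{equation}\label{eq:xbar}
 \grad w=D^2\bar P(x)(\bar x-x)+O_\eta(\ep|\bar x-x|^2),\qquad|\grad w-(\bar x-x)|\leq C_\eta\ep|\grad w|.
\end{equation}
Define
\begin{equation}\label{eq:H}
 \cH=\int_\Omega\big(\bar P(x)+\bar P^\circ(\grad P)-x\cdot\grad P\big)dx=\Big(\frac12+O_\eta(\ep)\Big)\|\grad w\|^2 .
\end{equation}
Put $V=J\grad\bar p$, so that $J(\grad P-x)=V(\bar x)+J(\bar x-x)$. By \eqref{eq:SG}, the material derivative of the integrand is $-u\cdot\grad w+(\bar x-x)\cdot V(\bar x)$. The first term integrates to zero, so
\[
 \frac{d\cH}{dt}=\int_\Omega(\bar x-x)\cdot\big(V(\bar x)-V(x)\big)+\int_\Omega(\bar x-x)\cdot V(x).
\]
For the steady solution, \eqref{eq:SG} reads $V=D^2\bar P\,\bar u$. Here $|\bar u|\leq C_\eta\ep$ and $\int\bar u\cdot\grad w=0$. By \eqref{eq:xbar}, the last integral is $O_\eta(\ep^2)\cH$. In the other integral we use $DV=\ep JD^2\cN\Theta+O_\eta(\ep^2)$ on $\Omega$, $|D^2V|\leq C_\eta\ep$, and the $L^\infty$ bound in \eqref{eq:lin}. This gives
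\begin{equation}\label{eq:Hdot}
 \frac{d\cH}{dt}=\ep\int_\Omega\grad w\cdot(JD^2\cN\Theta)\grad w+O_\eta(\ep^{5/4})\cH.
\end{equation}

\emph{Step 3: the perturbation stays near the lowest modes.} Let $\varphi(y)=\frac12|y_h|^2-\bar P^\circ(y)$. The integrand in \eqref{eq:H} is the sum of $\bar P-\frac12|x_h|^2$, of the energy density in Lemma \ref{lem:flow}, and of $-\varphi(\grad P)$. So $\cH+\int_K\varphi$ is constant in time. On the graph of $\bar\theta$ we have $\varphi=\bar\psi$ and $\pa_3\varphi=0$. Hence
\[
 \int_{\bar K}\varphi-\int_K\varphi=\int_{\T^2}\big(\bar\psi b+O(|b|^3)\big),
\]
and therefore
\begin{equation}\label{eq:EC1}
 \int_{\T^2}\bar\psi b\leq\cH+C_\eta\ep\|b\|^2+C\delta.
\end{equation}

By \eqref{eq:steady}, $\bar\theta=G'(-\bar\psi)$ for a convex function $G$ with $G''\leq\lambda_\ep/m_1$ and $G'(\R)=\R$. Its Legendre transform satisfies
\[
 G^*(\theta)\geq G^*(\bar\theta)-\bar\psi b+\frac{m_1}{2\lambda_\ep}b^2.
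\]
The integral of $G^*(\theta)$ is conserved. The slopes of $G^*$ are $O_\eta(\ep)$ on the range of $\theta_0$ and $\bar\theta$, so this integral differs from that of $G^*(\bar\theta)$ by at most $C\delta$. With \eqref{eq:EC1} we obtain
\[
 (1-C\eta)\,m_1\|b\|^2\leq2\cH+C\delta.
\]
On the other hand, \eqref{eq:N}, \eqref{eq:lin} and \eqref{eq:H} give
\[
 2\cH\leq m_1\|\Pi b\|^2+2^{-1/2}m_1\|(1-\Pi)b\|^2+C\eta\|b\|^2.
\]
So $\|b\|^2\leq C(\cH+\delta)$ and $\|(1-\Pi)b\|^2\leq C(\eta\cH+\delta)$. With $w_1=\cN\Pi b$, we conclude that
\begin{equation}\label{eq:shell}
 \|\grad w-\grad w_1\|^2\leq C(\eta\cH+\delta).
\end{equation}

\emph{Step 4: conclusion.} Both $w_1$ and $\cN\Theta$ change sign under the horizontal shift by $(\pi,\pi)$. So the integral in \eqref{eq:Hdot} vanishes when $w$ is replaced by $w_1$. Also $\|D^2\cN\Theta\|_{L^\infty}\leq C\eta^{-1/4}$. By \eqref{eq:shell}, for small $\ep$,
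\[
 \frac{d\cH}{dt}\leq C\ep\eta^{-1/4}(\eta\cH+\delta)^{1/2}(\cH+\delta)^{1/2}+C_\eta\ep^{5/4}\cH\leq C\ep\eta^{1/4}\Big(\cH+\frac\delta\eta\Big).
\]
The constants here and in \eqref{eq:gamma} are absolute, so we can fix $\eta$ with $C\ep\eta^{1/4}\leq\gamma/4$. Since $\cH(0)\leq C\delta^2$, Gr\"onwall's inequality finishes the proof.
\end{proof}

\section{Beyond plane solutions: blowup near a cellular flow}\label{sec:blowup}
We now fix $\eta$ as in Proposition \ref{prop:stable}, set $\bar\theta_\ep=\bar\theta$, and let all constants depend on $\eta$. We use the time variable $\tau=\gamma t$. Let $M\geq1$ bound the Lipschitz constant of $\bar U/\gamma$ for all small $\ep$. With $\kappa$ from Lemma \ref{lem:thick}, set
\[
 a=\frac1{300M},\qquad\mu=\frac a{10},\qquad\nu=\frac a{100\kappa}.
\]
Let $\theta_0$ satisfy \eqref{eq:super}. Then $\ep\geq\delta^\nu$, and $\delta$ is small when $\ep_0$ is. Define
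\begin{gather*}
 L=\log\frac1\delta,\qquad R=\delta^{1-30\nu},\qquad N=\delta^{-a},\qquad\beta=\delta^{1/25},\\
 T_1=(1+a)L,\qquad T_2=(1+3a)L.
\end{gather*}
We use only properties that the two saddles share. So we may assume that $\sa_1=0$ is the warmer one:
\begin{equation}\label{eq:gap}
 \theta_0(\sa_1)\geq\theta_0(\sa_2)+\delta^{1+\nu}.
\end{equation}
Suppose, for contradiction, that the classical solution exists for $0\leq\tau\leq T_2$. We will show that a warm curve through $\sa_1$ becomes surrounded by colder fluid coming from $\sa_2$, in violation of Lemma \ref{lem:thick}.

\subsection{The velocity near the saddle}
Let $U=\grad^\perp\psi$. Since $T_2\leq2L$, Proposition \ref{prop:stable} and \eqref{eq:Linf} give, on $[0,T_2]$,
\begin{equation}\label{eq:sup}
 \|\grad P^*-\grad\bar P^*\|_{L^\infty}\leq C\delta^{1/16},\qquad\gamma^{-1}\|U-\bar U\|_{L^\infty}\leq\delta^{1/20}.
\end{equation}
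Since $\bar U\cdot\grad g_\ep=0$, it follows that
\begin{equation}\label{eq:level}
 g_\ep\text{ varies by at most }CL\delta^{1/20}\leq\beta\text{ along each trajectory of }U.
\end{equation}
Fix $r_*\in(0,\frac12)$ with $|g_\ep|\leq\eta/2$ within distance $r_*$ of the saddles. By \eqref{eq:level}, a particle found there started in $\{|g_\ep|\leq\eta\}$, where $\bar\theta=\theta_c$. So $|\theta-\theta_c|\leq\delta$ for $|y_h|\leq r_*$ at all times. On the ball $B_{r_*}\subset\R^3$ define
\[
 v(y)=P^*(y_h,\theta_c-\delta+|y_3|),\qquad\bar v(y)=\bar P^*(y_h,\theta_c+|y_3|).
\]
By Lemma \ref{lem:PF}, $v$ is convex and $C^{1,1}$, with $\det D^2v\leq1$, and with equality for $|y_3|>2\delta$. The function $\bar v$ is the even extension of a smooth function with zero normal derivative. So it is bounded in $C^{2,1}$, with $\det D^2\bar v=1$ and $D^2\bar v=\Id+O(\ep)$. Moreover $|\grad v-\grad\bar v|\leq C\delta^{1/16}$, and $U-\bar U=-\grad^\perp(v-\bar v)(\cdot,0)$.

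\begin{lemma}\label{lem:coarse}
Let $\tau\in[0,T_2]$ and $\hat y=(\hat y_h,0)$ with $|\hat y_h|\leq10\beta$. Then, for all $y\in B_{r_*}$,
\begin{equation}\label{eq:coarse}
 |\grad(v-\bar v)(y)-\grad(v-\bar v)(\hat y)|\leq C\delta^{3\nu}\big(|y-\hat y|+R\big).
\end{equation}
\end{lemma}
\begin{proof}
Put $\omega=\delta^{6\nu}$ and $\rho_j=\vartheta^j\delta^{1/32}$. If $|y-\hat y|\geq\rho_0/2$, the claim follows from the uniform bound on $\grad v-\grad\bar v$.

Let $Q_0$ be the second-order Taylor polynomial of $\bar v$ at $\hat y$, shifted by a constant to agree with $v$ at $\hat y$. On $B_{\rho_0}(\hat y)$,
\[
 |v-Q_0|\leq C(\delta^{1/16}\rho_0+\rho_0^3)\leq\omega\rho_0^2.
\]
For $R\leq\rho\leq\rho_0$ we have
\[
 \rho^{-3}\int_{B_\rho(\hat y)}(1-\det D^2v)\leq C\delta/R\leq\omega^4.
\]
So we may apply Lemma \ref{lem:improve} repeatedly, after rescaling, as long as $\rho_j\geq R$. There are at most $CL$ steps. We obtain quadratic polynomials $Q_j$ with
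\[
 |v-Q_j|\leq\omega\rho_j^2\ \text{ on }B_{\rho_j}(\hat y),\qquad|D^2Q_j-D^2\bar v(\hat y)|\leq CL\omega\leq\delta^{3\nu}.
\]
The second bound keeps $D^2Q_j$ in the range required by that lemma.

Since $v$ is convex, its derivatives are bounded by difference quotients. Taking the step $\sqrt\omega\rho_j$ gives $|\grad v-\grad Q_j|\leq3\sqrt\omega\rho_j$ on $B_{\rho_j/2}(\hat y)$. Use this with the smallest $\rho_j\geq\max\{2|y-\hat y|,R\}$, and recall that $D^2\bar v$ varies by at most $C\rho_0$ on $B_{\rho_0}(\hat y)$. This proves \eqref{eq:coarse}.
\end{proof}

\subsection{Trajectories}
Let $(\xi,\zeta)$ be the linear coordinates along the unit unstable and stable eigenvectors of $D\bar U(0)$. These vectors are orthogonal up to $O(\ep)$. Put $\|y_h\|=\max\{|\xi|,|\zeta|\}$. Trajectories are lifted to $\R^2$, and a dot denotes $d/d\tau$.

Let $\Gamma=\{|\xi|\leq\beta,\ \zeta=0\}$, and let $\Gamma_\tau$ be its image under the flow of $U$.

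\begin{lemma}\label{lem:curve}
Some trajectory $y^0$ starting on $\Gamma$ satisfies $\|y^0(\tau)\|\leq\beta$ on $[0,T_2]$. The curve $\Gamma_{T_2}$ has diameter at least $\beta$.
\end{lemma}
\begin{proof}
We use Wa\.zewski's argument. In the box $\|y_h\|\leq\beta$, \eqref{eq:sup} gives $|\dot\xi-\xi|+|\dot\zeta+\zeta|\leq C(\beta^2+\delta^{1/20})\leq\beta/2$. So trajectories cannot leave through $|\zeta|=\beta$, and they cross $|\xi|=\beta$ transversally outwards. Let $A_\pm$ be the set of points of $\Gamma$ that first reach $|\xi|=\beta$ at a time $\tau<T_2$, with $\xi=\pm\beta$. These sets are disjoint, relatively open and nonempty. A relative boundary point of $A_\pm$ belongs to neither set. Its trajectory stays in the box and has $\xi(T_2)=\pm\beta$. Both claims follow.
\end{proof}

For any other trajectory $y$, put $z=y-y^0$, and now let $(\xi,\zeta)$ denote the coordinates of $z$. Fix $r_0\ll r_*$, independent of $\ep$, so small that $D\bar U/\gamma$ varies by much less than $\mu$ on $\{\|y_h\|\leq2r_0\}$. Since $\delta^{3\nu}/\gamma\leq C\delta^{2\nu}$, Lemma \ref{lem:coarse} gives
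\begin{equation}\label{eq:hyp}
 |\dot\xi-\xi|+|\dot\zeta+\zeta|\leq\mu\max\{\|z\|,R\}\qquad\text{whenever }\|z\|\leq r_0.
\end{equation}
Set
\[
 \theta_*=\theta_0(\sa_2)+\tfrac14\delta^{1+\nu},\qquad W=\{y_h:\theta(y_h,T_2)>\theta_*\}.
\]

\begin{lemma}\label{lem:area}
The set $W\cap\{\|y_h-y^0(T_2)\|\leq NR\}$ has area at most $CR^2$.
\end{lemma}
\begin{proof}
The flow preserves area. So it suffices to show that a trajectory with $\|z(T_2)\|\leq NR$ satisfies either $\|z(T_1)\|\leq R$ or $\theta_0(y(0))\leq\theta_*$.

Let $\mathcal C=\{|\zeta|\geq\max\{|\xi|,R\}\}$, and follow $z$ backwards from $T_2$. Outside $\mathcal C$ we have $\max\{\|z\|,R\}=\max\{|\xi|,R\}$. There \eqref{eq:hyp} gives $\frac d{d\tau}|\xi|\geq\frac12|\xi|$ whenever $|\xi|\geq R$. So until $z$ meets $\mathcal C$,
\[
 \|z(\tau)\|\leq\max\big\{R,\ NRe^{-(T_2-\tau)/2}\big\}.
\]
Since $T_2-T_1=2\log N$, we get $\|z(T_1)\|\leq R$ if $z$ avoids $\mathcal C$ on $[T_1,T_2]$.

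Otherwise $z(\tau_1)\in\mathcal C$ and $R\leq\|z(\tau_1)\|\leq NR$ for some $\tau_1\in[T_1,T_2]$. By \eqref{eq:hyp}, as $\tau$ decreases further, $z$ stays in $\mathcal C$ and $\|z\|=|\zeta|$ grows at an exponential rate between $1-\mu$ and $1+\mu$. It reaches the value $r_0$ at a time $\tau_0$ with
\[
 \frac a2L\leq T_1-\frac{\log(r_0/R)}{1-\mu}\leq\tau_0\leq T_2-\frac{\log(r_0/(NR))}{1+\mu}\leq6aL.
\]

By \eqref{eq:level}, $|g_\ep(y(\tau_0))-g_\ep(\sa_1)|\leq2\beta$. The point $y(\tau_0)$ is at a distance comparable to $r_0$ from $\sa_1$ and from the local unstable manifold of $\bar U$. So it is within $C\beta$ of a point $\bar y$ on the stable manifold. The backward $\bar U$-orbit of $\bar y$ is heteroclinic, and after time $\tau_0$ it is within $Ce^{-\tau_0/2}$ of a translate of $\sa_2$. By \eqref{eq:sup} and Gr\"onwall's inequality, the distance from $y(0)$ to this translate is at most
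\[
 Ce^{-\tau_0/2}+C\beta e^{M\tau_0}\leq C\delta^{a/4}+C\delta^{1/50}.
\]
Near the saddles $\bar\theta$ is constant, so $|\grad\theta_0|\leq C\delta$ there. Hence $\theta_0(y(0))\leq\theta_0(\sa_2)+C\delta^{1+a/4}\leq\theta_*$.
\end{proof}

\subsection{Crossing the threshold}
\begin{proof}[Proof of Theorem \ref{thm:main}]
On $\Gamma$ we have $\theta_0\geq\theta_0(\sa_1)-C\delta\beta$. By \eqref{eq:gap},
\begin{equation}\label{eq:warm}
 \theta(\cdot,T_2)\geq\theta_*+\tfrac12\delta^{1+\nu}\qquad\text{on }\Gamma_{T_2}.
\end{equation}
This curve is connected, contains $y^0(T_2)$, and has diameter at least $\beta\gg NR$. So it contains points $q_j$ with $|q_j-y^0(T_2)|=2jR$ for all integers $0\leq j\leq N/8$. The open discs $D_j$ of radius $R$ about $q_j$ are disjoint, and they lie in the box of Lemma \ref{lem:area}.

Fix $j$. Let $\bar q=(q_j,\theta_*-\theta_c+\delta)$, whose height lies in $[0,2\delta]$. At time $T_2$ define
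\[
 \tilde v(y)=R^{-2}\big(v(\bar q+Ry)-v(\bar q)-R\,\grad v(\bar q)\cdot y\big),\qquad|y|\leq1.
\]
This function is convex and nonnegative, and $\det D^2\tilde v\leq1$. Lemma \ref{lem:coarse} with $\hat y=(q_j,0)$ gives $|\grad\tilde v(y)-y|\leq C(\delta^{3\nu}+\ep)\leq\frac1{10}$. By \eqref{eq:dual} and \eqref{eq:warm}, $\tilde v(0,0,s)=0$ for $0\leq s\leq\sigma$, where
\[
 \sigma=\frac{\delta^{1+\nu}}{2R}=\frac12\delta^{31\nu}.
\]
Again by \eqref{eq:dual}, almost every point of $B_1$ with $y_3>0$ and $\det D^2\tilde v<1$ satisfies $q_j+Ry_h\in W$. Lemma \ref{lem:thick} therefore gives $|W\cap D_j|\geq c\,\sigma^\kappa R^2$.

Summing over $j$ and using Lemma \ref{lem:area}, we get $N\sigma^\kappa\leq C$. But
\[
 N\sigma^\kappa=2^{-\kappa}\delta^{-a+31\kappa\nu}\geq2^{-\kappa}\delta^{-a/2}.
\]
This is a contradiction when $\ep_0$ is small. So $\gamma T_*\leq T_2\leq2L$. By \eqref{eq:gamma} this is the first statement in \eqref{eq:blowup}. The second follows from Theorem \ref{thm:local}.
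\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifespan}]
As long as $\|\theta\|_{1,\alpha}$ is small, we have $\|\Phi\|_{2,\alpha}\leq C\|\theta\|_{1,\alpha}$, and $D^2P$ is bounded. By \eqref{eq:transportest} with $k=1$, $\|\theta\|_{1,\alpha}\leq C\ep$ for $t\leq c/\ep$. Theorem \ref{thm:local} gives the lower bound. For the upper bound, apply Theorem \ref{thm:main} to $\theta_0=\bar\theta_\ep+\ep^{2/\nu}\cos y_1$.
\end{proof}

\subsection{General data}
Our argument is by contradiction. It shows that the Hessian blows up on the active lid, but it gives neither the point nor the profile of the first singularity. It also concerns only data near the flows $\bar\theta_\ep$, and we do not know whether data that blow up are dense among all smooth admissible data. The logarithm in Theorem \ref{thm:lifespan} is the time a steady saddle needs to compress a smooth profile to the threshold of Lemma \ref{lem:thick}. Whether it can be removed remains open.

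\begin{thebibliography}{99}
\small

\bibitem{ACDF} L. Ambrosio, M. Colombo, G. De Philippis and A. Figalli, A global existence result for the semigeostrophic equations in three dimensional convex domains, \emph{Discrete Contin. Dyn. Syst.} 34 (2014), 1251--1268.

\bibitem{Armegioiu} V. Armegioiu, The semigeostrophic--Euler limit via perturbative Monge--Amp\`ere estimates, arXiv:2601.04797.

\bibitem{Arnold} V. I. Arnold, On an a priori estimate in the theory of hydrodynamical stability, \emph{Izv. Vyssh. Uchebn. Zaved. Mat.} (1966), no. 5, 3--5.

\bibitem{BB} J.-D. Benamou and Y. Brenier, Weak existence for the semigeostrophic equations formulated as a coupled Monge-Amp\`ere/transport problem, \emph{SIAM J. Appl. Math.} 58 (1998), 1450--1461.

\bibitem{BB2} J.-D. Benamou and Y. Brenier, A computational fluid mechanics solution to the Monge-Kantorovich mass transfer problem, \emph{Numer. Math.} 84 (2000), 375--393.

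\bibitem{BC} Y. Brenier and M. Cullen, Rigorous derivation of the $x$-$z$ semigeostrophic equations, \emph{Commun. Math. Sci.} 7 (2009), 779--784.

\bibitem{BL} Y. Brenier and G. Loeper, A geometric approximation to the Euler equations: the Vlasov-Monge-Amp\`ere system, \emph{Geom. Funct. Anal.} 14 (2004), 1182--1218.

\bibitem{Caf1} L. A. Caffarelli, A localization property of viscosity solutions to the Monge-Amp\`ere equation and their strict convexity, \emph{Ann. of Math.} 131 (1990), 129--134.

\bibitem{Caf2} L. A. Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation, \emph{Ann. of Math.} 131 (1990), 135--150.

\bibitem{CMT} P. Constantin, A. J. Majda and E. Tabak, Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar, \emph{Nonlinearity} 7 (1994), 1495--1533.

\bibitem{Cordoba} D. C\'ordoba, Nonexistence of simple hyperbolic blow-up for the quasi-geostrophic equation, \emph{Ann. of Math.} 148 (1998), 1135--1152.

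\bibitem{CF} M. Cullen and M. Feldman, Lagrangian solutions of semigeostrophic equations in physical space, \emph{SIAM J. Math. Anal.} 37 (2006), 1371--1395.

\bibitem{CP} M. J. P. Cullen and R. J. Purser, An extended Lagrangian theory of semi-geostrophic frontogenesis, \emph{J. Atmos. Sci.} 41 (1984), 1477--1497.

\bibitem{Denisov} S. A. Denisov, Infinite superlinear growth of the gradient for the two-dimensional Euler equation, \emph{Discrete Contin. Dyn. Syst.} 23 (2009), 755--764.

\bibitem{FT} M. Feldman and A. Tudorascu, The semi-geostrophic system: weak-strong uniqueness under uniform convexity, \emph{Calc. Var. Partial Differential Equations} 56 (2017).

\bibitem{Figalli} A. Figalli, \emph{The Monge-Amp\`ere Equation and Its Applications}, European Mathematical Society, 2017.

\bibitem{HK} S. He and A. Kiselev, Small-scale creation for solutions of the SQG equation, \emph{Duke Math. J.} 170 (2021), 1027--1041.

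\bibitem{Hoskins} B. J. Hoskins, The geostrophic momentum approximation and the semi-geostrophic equations, \emph{J. Atmos. Sci.} 32 (1975), 233--242.

\bibitem{HB} B. J. Hoskins and F. P. Bretherton, Atmospheric frontogenesis models: mathematical formulation and solution, \emph{J. Atmos. Sci.} 29 (1972), 11--37.

\bibitem{LW} S. Lisai and M. Wilkinson, Smooth solutions of the surface semi-geostrophic equations, arXiv:1902.05303.

\bibitem{Loeper} G. Loeper, A fully nonlinear version of the incompressible Euler equations: the semigeostrophic system, \emph{SIAM J. Math. Anal.} 38 (2006), 795--823.

\bibitem{MBNW} T. Manole, S. Balakrishnan, J. Niles-Weed and L. Wasserman, Plugin estimation of smooth optimal transport maps, \emph{Ann. Statist.} 52 (2024), 966--998.

\bibitem{RB} F. Ragone and G. Badin, A study of surface semi-geostrophic turbulence: freely decaying dynamics, \emph{J. Fluid Mech.} 792 (2016), 740--774.

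\bibitem{Silini} L. Silini, Local existence of smooth solutions for the semigeostrophic equations on curved domains, arXiv:2206.06191.

\bibitem{TT} E. Tadmor and C. Tan, Critical threshold for global regularity of the Euler-Monge-Amp\`ere system with radial symmetry, \emph{SIAM J. Math. Anal.} 54 (2022), 4280--4296.

\bibitem{Wilkinson} M. Wilkinson, Local-in-time physical solutions of the incompressible semi-geostrophic equations in Eulerian coordinates, arXiv:1807.01006.

\bibitem{Zlatos} A. Zlato\v{s}, Exponential growth of the vorticity gradient for the Euler equation on the torus, \emph{Adv. Math.} 268 (2015), 396--403.

\end{thebibliography}

\end{document}
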